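\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\CU}{{\mathcal U}}
\newcommand{\CV}{{\mathcal V}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\dd}{{\mathrm{d}}}
\newcommand{\e}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\begin{document}

\title[Localization with decaying randomness]{Localization in One Dimension for Decaying Randomness with Arbitrary Single-Site Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

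\begin{abstract}
We prove spectral and dynamical localization for discrete one-dimensional Schr\"odinger operators with bounded independent potentials, assuming only that a suitably measured total variance up to site $n$ exceeds an absolute constant times $\log|n|$. This condition is optimal up to the constant. The single-site distributions may be singular and may degenerate at infinity, and their means are arbitrary. In particular, adding $\pm(1+|n|)^{-\alpha}$ with independent fair signs to any bounded potential almost surely produces pure point spectrum if $0\le\alpha<1/2$. For zero background we also find the exact decay rate of the eigenfunctions and, when $\alpha=1/2$, the exact transition between pure point and singular continuous spectrum. Such results for decaying potentials previously required an absolutely continuous distribution or an average over boundary conditions.
\end{abstract}

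\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The Result in Brief}

Let $\LL$ be $\Z$ or $\Z_+=\{1,2,\ldots\}$, and consider the operator
\[
[H\psi](n)=\psi(n+1)+\psi(n-1)+V(n)\psi(n)
\]
in $\ell^2(\LL)$, with $\psi(0)=0$ if $\LL=\Z_+$. The following statement is the model case of our results.

\begin{theorem}[decaying random potentials]\label{t:model}
Let $V(n)=W(n)+\lambda(1+|n|)^{-\alpha}X_n$, where $W$ is a bounded nonrandom real sequence, $\lambda>0$, and the $X_n$ are bounded, independent, identically distributed {\rm(}i.i.d.{\rm)} real random variables with mean zero and variance one.
\begin{itemize}
\item[(a)] If $0\le\alpha<1/2$, or if $\alpha=1/2$ and $\lambda\ge 1000$, then $H$ almost surely has pure point spectrum.
\item[(b)] If $\alpha=1/2$ and $W=0$, then almost surely the spectrum of $H$ is pure point in $\{E:E^2\ge 4-\lambda^2\}$ and purely singular continuous in $\{E:E^2<4-\lambda^2\}$.
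\end{itemize}
\end{theorem}

For $X_n$ with a density, results of this kind go back to Simon \cite{S82} and Delyon, Simon and Souillard \cite{DSS}, and the exact form of (b) is due to Kiselev, Last and Simon \cite{KLS}. Here nothing is assumed about the regularity of the distribution, so the Bernoulli case $X_n=\pm1$ is included. We start from the proof of localization for i.i.d.\ potentials by Bucaj, Damanik, Fillman, Gerbuz, VandenBoom, Wang and Zhang \cite{B+}, and adapt it to a setting in which the Lyapunov exponent vanishes or does not exist.

\subsection{What Is Proved Here}

Throughout the paper, the $V(n)$, $n\in\LL$, are independent real random variables with $|V(n)|\le K$ for some constant $K$. We measure the randomness at site $n$ by
\[
s_n=\E\min\big\{1,(V(n)-V'(n))^2\big\},
\]
where $V'$ is an independent copy of $V$. This is comparable to the variance of $V(n)$, and equals twice the variance if $V(n)$ takes values in an interval of length one. For $m\le n$, put
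\[
S(m,n)=S(n,m)=\sum_{m<k<n}\min\{s_k,s_{k+1}\}.
\]

\begin{theorem}[spectral and dynamical localization]\label{t:main}
Let $\gamma=10^{-6}$, and suppose that
\begin{equation}\label{eq:hyp}
A_m:=\sum_{n\in\LL}e^{-\gamma S(m,n)}<\infty
\end{equation}
for one, and hence every, $m\in\LL$. Then there is a constant $C$, depending only on $K$, such that
\begin{equation}\label{eq:DL}
\E\Big(\sup_{|f|\le1}|\langle\delta_n,f(H)\delta_m\rangle|\Big)\le CA_m\,e^{-2\gamma S(m,n)}
\end{equation}
for all $m,n\in\LL$, where the supremum is over Borel functions. Almost surely, $H$ has pure point spectrum, and each eigenfunction obeys $|\psi(n)|\le C_\psi e^{-\gamma S(0,n)}$.
\end{theorem}

Adding a bounded nonrandom potential does not affect \eqref{eq:hyp}. In particular, on the half-line the theorem holds for each fixed boundary condition. In the setting of Theorem~\ref{t:model}, $S(0,n)$ is comparable to $|n|^{1-2\alpha}$ if $\alpha<1/2$, and equals $(2\lambda^2+o(1))\log|n|$ if $\alpha=1/2$. Thus Theorem~\ref{t:main} implies part (a).

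The theorem also applies when the randomness becomes rare instead of small. An example is $V=W+\xi$ with $\xi(n)\in\{0,1\}$ and $\PP(\xi(n)=1)=(2+|n|)^{-\theta}$, $0<\theta<1$. If the variances are bounded below, then $\sup_m A_m<\infty$, and \eqref{eq:DL} is exponential dynamical localization in expectation.

Without a background we can identify the exact rates. Let $0<\alpha\le1/2$ and $\lambda>0$, and suppose that for all large $|n|$,
\begin{equation}\label{eq:decay}
|V(n)|\le C|n|^{-\alpha},\qquad \E V(n)=0,\qquad \E V(n)^2=\lambda^2|n|^{-2\alpha}+O(|n|^{-3\alpha}).
\end{equation}
The essential spectrum is then $[-2,2]$. For a solution of
\begin{equation}\label{eq:eve}
u(n+1)+u(n-1)+V(n)u(n)=Eu(n),
\end{equation}
write
\[
\vec u(n)=(u(n+1),u(n))^\top,\qquad R_u(n)=\|\vec u(n)\|.
\]
The transfer matrix $T^E(n,m)\in\SL(2,\R)$ maps $\vec u(m)$ to $\vec u(n)$. For $m\le n$ it depends only on the values of $V$ in $(m,n]$. Let $\mu$ be the sum of the spectral measures of the vectors $\delta_j$, $j\in\{0,1\}\cap\LL$; every spectral measure of $H$ is absolutely continuous with respect to $\mu$. Finally, put
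\[
h_n=\sum_{j=1}^{|n|}j^{-2\alpha},\qquad \beta(E)=\frac{\lambda^2}{2(4-E^2)}.
\]

\begin{theorem}[Lyapunov behavior]\label{t:lyap}
Assume \eqref{eq:decay}. Almost surely, for $\mu$-almost every $E\in(-2,2)$ there is a real solution $u$ of \eqref{eq:eve}, with $u(0)=0$ if $\LL=\Z_+$, such that
\[
\lim_{|n|\to\infty}\frac{\log R_u(n)}{h_n}=-\beta(E),
\qquad\text{and moreover}\qquad
\lim_{|n|\to\infty}\frac{\log\|T^E(n,0)\|}{h_n}=\beta(E).
\]
\end{theorem}

This is the counterpart of \cite[Theorem~1.2]{B+} for decaying potentials. It gives the decay rate of every eigenfunction with energy in $(-2,2)$. It also leads to the next result, which contains Theorem~\ref{t:model}(b).

\begin{theorem}[the spectral transition]\label{t:critical}
Assume \eqref{eq:decay} with $\alpha=1/2$. Almost surely, $\mu$ is pure point on $\{E:E^2\ge4-\lambda^2\}$ and purely singular continuous on $\{E:E^2<4-\lambda^2\}$. For $\mu$-almost every $E$ in the latter set,
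\[
\lim_{\eta\downarrow0}\frac{\log\mu([E-\eta,E+\eta])}{\log\eta}=1-\frac{\lambda^2}{4-E^2}.
\]
\end{theorem}

Taking $\lambda$ slightly below $2$ shows that Theorem~\ref{t:main} would be false with any $\gamma>1/8$. So \eqref{eq:hyp} is optimal up to the value of $\gamma$. We do not determine the best value.

\subsection{Background and Context}

Two methods have been available for decaying randomness. The first is due to Kunz and Souillard \cite{KS}. It allows a nonrandom background \cite{DKS} and distributions that shrink with $n$, and it was used in \cite{S82,DSS}; see \cite{DG} for a more recent extension. It rests on a change of variables in the potential, and so it requires densities.

The second method determines the behavior of solutions at a fixed energy and then applies spectral averaging. It was carried out by Kotani and Ushiroya \cite{KU} in the continuum and by Kiselev, Last and Simon \cite{KLS} on the lattice; see \cite{BMT} for dynamical results. The fixed-energy analysis of \cite{KLS} needs no regularity, and neither does their proof of purely absolutely continuous spectrum in $(-2,2)$ for $\alpha>1/2$. Their results on point spectrum and on dimension, however, need an average over the boundary condition or an absolutely continuous distribution at the first site. No soft argument removes this average. By theorems of Gordon \cite{Gor} and del Rio, Makarov and Simon \cite{DMS}, each realization of the potential has no eigenvalues in $(-2,2)$ for a dense $G_\delta$ set of boundary conditions.

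For singular distributions, localization in the i.i.d.\ case was proved by Carmona, Klein and Martinelli \cite{CKM}, and again by Shubin, Vakilian and Wolff \cite{SVW}. Proofs without multi-scale analysis were given in \cite{B+,JZ}, and exponential dynamical localization in expectation was obtained in \cite{GZ}. The closest predecessor of Theorem~\ref{t:main} is the theorem of Gorodetski and Kleptsyn \cite{GK}, who treat bounded independent potentials whose variances are bounded away from zero. Zieber \cite{Z} extended it to unbounded potentials, again under a uniform nondegeneracy assumption. Such assumptions exclude decaying randomness. To our knowledge, the Bernoulli case of Theorem~\ref{t:model} was open for every $0<\alpha\le 1/2$, even with $W=0$.

\subsection{Strategy of the Proof}

The scheme of \cite{B+}, which builds on work of Bourgain and Schlag \cite{BS}, has three steps: positivity, a large deviation estimate that is uniform in the energy and the initial vector, and the elimination of double resonances. In the last step, the potential in one region singles out a short list of energies. The fixed-energy estimate is then applied at those energies in an independent region. We keep this scheme, but each step takes a different form.

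In Section~\ref{s:pos} we prove a lower bound for transfer matrices that survives multiplication by arbitrary fixed matrices on both sides. In Section~\ref{s:ldt} we deduce that a solution with given initial data is unlikely to end near its running minimum. This large deviation estimate refers to no growth rate.

In Section~\ref{s:res} we consider an eigenfunction that is not small at two distant sites, and we cut it at its minimum between them. If that minimum is $r$, then either side determines the energy to accuracy about $r^2$, up to polynomially many choices. This is just the accuracy needed to apply the large deviation estimate on the other side. Thus $r$ cancels, and no Wegner estimate is required. The resulting bound is uniform in the volume, and Theorem~\ref{t:main} follows in Section~\ref{s:loc}.

Theorems~\ref{t:lyap} and \ref{t:critical} are proved in Section~\ref{s:decay}. When $\alpha=1/2$, a union bound over energies would lose the exact threshold, so there we weight the energies by the spectral measure.

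\section{A Quantitative Form of Positivity}\label{s:pos}

This section provides our substitute for a positive Lyapunov exponent. The use of the action of $\SL(2,\R)$ on $L^2(\R^2)$ for this purpose goes back to F\"urstenberg \cite{F} and Virtser \cite{V}. For quantitative and non-stationary versions, see \cite{SVW} and \cite{Gol}. We give a short proof with explicit constants.

\begin{prop}\label{p:pos}
For all $E\in\R$, $m\le n$, and nonrandom $B_1,B_2\in\SL(2,\R)$,
\[
\E\,\|B_1T^E(n,m)B_2\|^{-1}\le e^{-S(m,n)/1800}.
\]
\end{prop}

Let $\CU(g)f=f\circ g^{-1}$. This is an orthogonal representation of $\SL(2,\R)$ on the real Hilbert space $L^2(\R^2)$. Write
\[
U_t=\begin{bmatrix}1&t\\0&1\end{bmatrix},\qquad L_t=\begin{bmatrix}1&0\\t&1\end{bmatrix}.
\]

\begin{lemma}\label{l:pingpong}
Let $\|f\|=1$. Then either $\|\CU(U_t)f-f\|\ge\frac1{15}\min\{1,|t|\}$ for all $t\in\R$, or the same holds for all $t$ with $L_t$ in place of $U_t$.
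\end{lemma}

\begin{proof}
Let $Y=\{x:|x_1|<|x_2|\}$ and suppose $\|\chi_Yf\|^2\ge1/2$. For $|t|\ge2$ the sets $Y$, $U_tY$, $U_{-t}Y$ are disjoint. Hence $\|\chi_{U_{\pm t}Y}f\|\le1/2$ for one choice of sign, while $\|\chi_{U_{\pm t}Y}\,\CU(U_{\pm t})f\|=\|\chi_Yf\|$. Therefore
\[
\|\CU(U_t)f-f\|=\|\CU(U_{-t})f-f\|\ge 2^{-1/2}-2^{-1}\ge1/5.
\]
For $0<|t|<2$, apply this to $Nt$ with $N=\lceil2/|t|\rceil\le3/\min\{1,|t|\}$, and use $\|\CU(U_{Nt})f-f\|\le N\|\CU(U_t)f-f\|$. If $\|\chi_Yf\|^2<1/2$, exchange the two coordinates.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:pos}]
With $x=E-V(k+1)$ and $y=E-V(k)$, we have
\[
T^E(k+1,k-1)=\begin{bmatrix}x&-1\\1&0\end{bmatrix}\begin{bmatrix}y&-1\\1&0\end{bmatrix}=-U_xL_{-y}.
\]
By independence, $\|\E\,\CU(T^E(k+1,k-1))\|=\|P_1P_2\|$, where $P_1=\E\,\CU(U_x)$ and $P_2=\E\,\CU(L_{-y})$ are contractions. If $\|f\|=1$ and primes denote independent copies, then
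\[
\|P_1f\|^2=1-\tfrac12\E\|\CU(U_{x-x'})f-f\|^2,\qquad
\|P_2^*f\|^2=1-\tfrac12\E\|\CU(L_{y-y'})f-f\|^2.
\]
So Lemma~\ref{l:pingpong} gives $\|P_1f\|\,\|P_2^*f\|\le\exp(-\min\{s_k,s_{k+1}\}/900)$. Given a unit vector $g$ with $P_2g\ne0$, take $f=P_2g/\|P_2g\|$. Then $\|P_2g\|=\langle P_2^*f,g\rangle\le\|P_2^*f\|$, so that $\|P_1P_2g\|\le\|P_1f\|\,\|P_2^*f\|$. Thus
\[
\|P_1P_2\|\le\exp(-\min\{s_k,s_{k+1}\}/900).
\]
Now group the sites of $(m,n]$ into pairs $\{k,k+1\}$, with $k$ of the parity that contributes more to $S(m,n)$. Unpaired sites contribute contractions. By independence,
\[
\|\E\,\CU(B_1T^E(n,m)B_2)\|=\|\E\,\CU(T^E(n,m))\|\le e^{-S(m,n)/1800}.
\]
Finally, if $f$ is the normalized multiple of $e^{-|x|^2}$, a Gaussian integral gives
\[
\langle\CU(g)f,f\rangle=\frac{2}{\|g\|+\|g\|^{-1}}\ge\|g\|^{-1}
\]
for all $g\in\SL(2,\R)$. The proposition follows.
\end{proof}

\section{A Large Deviation Estimate for Individual Solutions}\label{s:ldt}

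The goal of this section is to pass from norms to solutions with prescribed initial data. We also determine how far the energy and the data can be moved without changing a solution appreciably. Put
\[
\hat\Sigma=[-K-3,K+3],\qquad\Gamma=2K+4,
\]
so that $\|T^E(k,k-1)\|\le\Gamma$ for $E\in\hat\Sigma$. In Sections~\ref{s:ldt}--\ref{s:loc}, $C$ and $M_0$ denote sufficiently large constants that depend only on $K$.

\begin{lemma}\label{l:tri}
Let $u\ne0$ be a real solution at energy $E\in\hat\Sigma$. Write $R_k=R_u(k)$, and let $O_k$ be the rotation that takes $\vec e_1=(1,0)^\top$ to $\vec u(k)/R_k$. There are real numbers $x_k$ such that, for all $i,j,k$,
\begin{equation}\label{eq:tri}
O_j^{-1}T^E(j,i)O_i=\begin{bmatrix}R_j/R_i&R_iR_j(x_j-x_i)\\0&R_i/R_j\end{bmatrix},
\qquad|x_k-x_{k-1}|\le\frac{\Gamma}{R_kR_{k-1}}.
\end{equation}
In particular, if $R_k\ge\rho$ on $[m,n]$, then
\begin{equation}\label{eq:Tbound}
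\|T^E(j,i)\|\le\big(1+\Gamma(n-m)\big)\rho^{-2}R_iR_j\quad\text{for } i,j\in[m,n].
\end{equation}
\end{lemma}

\begin{proof}
The matrix $O_k^{-1}T^E(k,k-1)O_{k-1}$ is unimodular, has norm at most $\Gamma$, and maps $\vec e_1$ to $(R_k/R_{k-1})\vec e_1$. Its upper right entry defines $x_k-x_{k-1}$. With $D(r)=\mathrm{diag}(r,1/r)$, the matrix then equals $D(R_k)U_{x_k-x_{k-1}}D(R_{k-1})^{-1}$. Multiplying these matrices gives \eqref{eq:tri}, and \eqref{eq:Tbound} follows.
\end{proof}

\begin{prop}\label{p:ldt}
For all $E\in\hat\Sigma$, $m\le n$, and unit vectors $\vec v\in\R^2$,
\[
\PP\Big(\|T^E(n,m)\vec v\|\le3\min_{m\le k\le n}\|T^E(k,m)\vec v\|\Big)\le C(1+n-m)^2e^{-S(m,n)/1800}.
\]
\end{prop}

\begin{proof}
Let $\ell=n-m$, and apply Lemma~\ref{l:tri} to the solution with $\vec u(m)=\vec v$. Note that $O_m$ is nonrandom. On the event in question, $R_n^2|x_n-x_m|\le9\Gamma\ell$. Moreover,
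\[
O_n^{-1}T^E(n,m)O_mD(R_n)^{-1}=U_{R_n^2(x_n-x_m)}.
\]
If $p$ is an integer nearest to $\log R_n$, we get $|p|\le\ell\log\Gamma+1$ and
\[
\|T^E(n,m)O_mD(e^{-p})\|\le2(1+9\Gamma\ell).
\]
For each fixed $p$, this inequality has probability at most $2(1+9\Gamma\ell)e^{-S(m,n)/1800}$, by Proposition~\ref{p:pos} and Markov's inequality. Summing over $p$ completes the proof.
\end{proof}

\begin{lemma}\label{l:stab}
Let $m\le n$ and $M\ge\max\{n-m,M_0\}$. Let $u$ be a real solution at energy $E\in\hat\Sigma$ with $0<\rho\le R_u\le M$ on $[m,n]$. If $w$ is a solution at energy $E'$ and
\[
|E-E'|\le\rho^2M^{-5},\qquad\|\vec w(m)-\vec u(m)\|\le\rho^2M^{-5},
\]
then $\frac12R_u\le R_w\le\frac32R_u$ on $[m,n]$.
\end{lemma}

\begin{proof}
Let $\delta=\max_{m\le j\le n}\|\vec w(j)-\vec u(j)\|/R_u(j)$. Variation of constants gives
\[
\vec w(j)-\vec u(j)=T^E(j,m)\big(\vec w(m)-\vec u(m)\big)+(E'-E)\sum_{m<i\le j}w(i)\,T^E(j,i)\vec e_1.
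\]
Using \eqref{eq:Tbound} and $|w(i)|\le(1+\delta)M$, we obtain
\[
\delta\le2\Gamma M\cdot M^{-5}\big(M+(1+\delta)M^3\big)\le2\Gamma M^{-1}(2+\delta).
\]
Hence $\delta\le1/2$ once $M\ge10\Gamma$.
\end{proof}

\section{Elimination of Double Resonances}\label{s:res}

We now come to the central estimate. For a finite interval $\Lambda=[a,b]\subset\LL$, let $H_\Lambda$ be the restriction of $H$ to $\Lambda$. Its eigenfunctions $\psi$ are taken real and normalized, and are extended by $\psi(a-1)=\psi(b+1)=0$. We will use the Wronskian identity: if $\varphi$ and $\varphi'$ solve \eqref{eq:eve} on $(i,j]$ at energies $E$ and $E'$, then
\begin{equation}\label{eq:wronsk}
\det\big(\vec\varphi(j),\vec\varphi\,'(j)\big)-\det\big(\vec\varphi(i),\vec\varphi\,'(i)\big)=(E-E')\sum_{i<l\le j}\varphi(l)\varphi'(l).
\end{equation}

\begin{prop}\label{p:res}
Let $a-1\le m<n\le b$ and $M\ge\max\{n-m,M_0\}$. The probability that $H_\Lambda$ has an eigenfunction $\psi$ with
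\begin{equation}\label{eq:twopeaks}
R_\psi(m)\ge M^{-1}\quad\text{and}\quad R_\psi(n)\ge M^{-1}
\end{equation}
is at most $M^{21}e^{-S(m,n)/3600}$.
\end{prop}

It is essential that this bound does not depend on $\Lambda$.

\begin{proof}
Let $k\in[m,n]$ and $r\in\{1,\frac12,\frac14,\ldots\}$. We say that an eigenfunction obeying \eqref{eq:twopeaks} has \emph{type} $(k,r)$ if
\[
r/2<R_\psi(k)=\min_{m\le j\le n}R_\psi(j)\le r.
\]
The minimum lies between $\Gamma^{-M}M^{-1}$ and $1$, so at most $M^3$ types can occur. It therefore suffices to bound the probability of each type by $M^{18}e^{-S(m,n)/3600}$.

Fix $(k,r)$. We have $S(m,n)\le S(m,k)+S(k,n)+1$, and the situation is symmetric under reflection of $\Lambda$. So we may assume that
\begin{equation}\label{eq:half}
S(m,k)\ge\tfrac12\big(S(m,n)-1\big).
\end{equation}
Put $\eta=r^2M^{-6}$. Let $G=\eta\Z\cap\hat\Sigma$, and let $G'$ be a set of equally spaced points on the unit circle, with spacing between $\eta/2$ and $\eta$. We will use the potential on $(k,b]$ to locate the energy, the potential on $[a,m]$ to locate the initial direction, and the potential on $(m,k]$ for the large deviation estimate.

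Let $\CE$ be the set of $E\in\hat\Sigma$ for which \eqref{eq:eve} has a real solution $\varphi$ on $(k,b]$ with
\[
\varphi(b+1)=0,\qquad\sum_{k<j\le b}\varphi(j)^2\le1,\qquad R_\varphi(k)\le r,\qquad R_\varphi(n)\ge M^{-1}.
\]
This set depends only on the potential on $(k,b]$.

\begin{claim}\label{c:1}
At most $M^{12}$ points of $G$ lie within distance $\eta$ of $\CE$.
\end{claim}

\begin{proof}
Consider points $E_i\in\CE$ with mutual distances at least $r^2M^3$. We show that there are at most $16M^2$ of them. If $r\ge M^{-1}$, then $r^2M^3$ exceeds the length of $\hat\Sigma$, and there is at most one.

Let $r<M^{-1}$. If $\CE$ is nonempty, this forces $k<n$. View the corresponding solutions $\varphi_i$ as vectors in $\ell^2((k,b])$. By \eqref{eq:wronsk},
\[
|\langle\varphi_i,\varphi_j\rangle|\le r^2/|E_i-E_j|\le M^{-3}\quad\text{for }i\ne j.
\]
Each $\varphi_i$ has modulus at least $1/(2M)$ at one of the sites $n$, $n+1$, and that site belongs to $(k,b]$. Suppose $p$ of them do so at the same site, and choose their signs to make them positive there. Estimating the squared norm of their sum from both sides gives
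\[
\frac{p^2}{4M^2}\le p+p^2M^{-3},
\]
so $p\le8M^2$. This proves the bound $16M^2$.

A maximal family of such points shows that $\CE$ is covered by $16M^2$ intervals of length $2r^2M^3=2M^9\eta$. The number of grid points in question is thus at most $16M^2(2M^9+3)\le M^{12}$.
\end{proof}

For $E'\in G$, let $\CV(E')$ be the set of unit vectors $\vec\varphi(m)/R_\varphi(m)$, where $\varphi$ is a real solution of \eqref{eq:eve} on $[a,m]$ at some energy in $[E'-\eta,E'+\eta]$, with
\[
\varphi(a-1)=0,\qquad\sum_{a\le j\le m}\varphi(j)^2\le1,\qquad R_\varphi(m)\ge M^{-1}.
\]
This set depends only on $E'$ and the potential on $[a,m]$.

\begin{claim}\label{c:2}
At most $M^3$ points of $G'$ lie within distance $\eta$ of $\CV(E')$.
\end{claim}

\begin{proof}
By \eqref{eq:wronsk}, any two vectors in $\CV(E')$ have determinant at most $2\eta M^2$ in modulus. Thus $\CV(E')$ is contained in two arcs of length at most $2\pi\eta M^2$.
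\end{proof}

Call $(E',\vec v)\in G\times G'$ a \emph{candidate} if $E'$ is within $\eta$ of $\CE$ and $\vec v$ is within $\eta$ of $\CV(E')$. By the two claims, there are never more than $M^{15}$ candidates. The event that a given pair is a candidate is semi-algebraic in the potential, hence measurable, and it does not involve the potential on $(m,k]$.

Suppose now that $\psi$ has type $(k,r)$ and eigenvalue $E$. Put $u=\psi/R_\psi(m)$, and choose $(E',\vec v)\in G\times G'$ with $|E-E'|\le\eta$ and $\|\vec u(m)-\vec v\|\le\eta$. The restrictions of $\psi$ show that $E\in\CE$ and $\vec u(m)\in\CV(E')$, so this pair is a candidate. On $[m,k]$ we have $r/2\le R_u\le M$, and $R_u$ is smallest at $k$. Since $\eta\le(r/2)^2M^{-5}$, Lemma~\ref{l:stab} yields
\begin{equation}\label{eq:rare}
\|T^{E'}(k,m)\vec v\|\le3\min_{m\le j\le k}\|T^{E'}(j,m)\vec v\|.
\end{equation}
For a fixed pair, the event \eqref{eq:rare} depends only on the potential on $(m,k]$. By Proposition~\ref{p:ldt} and \eqref{eq:half}, its probability is at most $M^3e^{-S(m,n)/3600}$. By independence, the probability that type $(k,r)$ occurs is at most
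\[
M^3e^{-S(m,n)/3600}\sum_{(E',\vec v)\in G\times G'}\PP\big((E',\vec v)\text{ is a candidate}\big)\le M^{18}e^{-S(m,n)/3600}.\qedhere
\]
\end{proof}

\section{Proof of Spectral and Dynamical Localization}\label{s:loc}

Proposition~\ref{p:res} controls eigenfunctions one at a time. To sum over them, we count those that are not small at a given site, in the spirit of \cite{DJLS}.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Fix a finite interval $\Lambda\subset\LL$ and $m,n\in\Lambda$. We first estimate
\[
Q_\Lambda(m,n)=\sum_\psi|\psi(m)\psi(n)|\le1,
\]
where $\psi$ runs through an orthonormal basis of eigenfunctions of $H_\Lambda$. Write $A=A_m\ge1$ and $M_j=e^{4\gamma S(m,j)}$, so that
\[
\sum_jM_j^{-1/2}\le\sum_jM_j^{-1/4}=A.
\]
Since $M_j$ does not decrease as $j$ moves away from $m$, we also have $|j-m|\le AM_j^{1/4}$.

Put $t=M_n$. Our goal is the bound
\begin{equation}\label{eq:finvol}
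\E\,Q_\Lambda(m,n)\le CAt^{-1/2}=CAe^{-2\gamma S(m,n)}.
\end{equation}
This is trivial unless $t\ge\max\{M_0,4A^2\}$, which we now assume. Then $M_j\ge t$ implies $M_j\ge\max\{|j-m|,M_0\}$. For such $j\in\Lambda$, let $\CB_j$ be the event that some eigenfunction has both $R_\psi(m)\ge1/M_j$ and $R_\psi(j)\ge1/M_j$. Since $88\gamma<1/3600$, Proposition~\ref{p:res} gives $\PP(\CB_j)\le1/M_j$. Hence the union $\CB$ of these events obeys
\[
\PP(\CB)\le\sum_{M_j\ge t}M_j^{-1}\le At^{-1/2}.
\]

Suppose that $\CB$ does not occur. For $\tau\ge t$, let $\nu(\tau)$ be the number of basis elements with $R_\psi(m)\ge1/\tau$. Each of them satisfies $|\psi(j)|<1/M_j$ whenever $M_j\ge\tau$. Since
\[
\sum_{M_j\ge\tau}M_j^{-2}\le A\tau^{-3/2}\le1/2,
\]
each has at least half of its mass on $\{j:M_j<\tau\}$, a set of at most $A\tau^{1/2}$ sites. Orthonormality gives $\nu(\tau)\le2A\tau^{1/2}$.

The eigenfunctions with $R_\psi(m)\ge1/t$ have $|\psi(n)|<1/t$. Sorting the others dyadically according to $R_\psi(m)$, we obtain
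\[
Q_\Lambda(m,n)\le\frac{\nu(t)}t+\sum_{i\ge0}\frac{\nu(2^{i+1}t)}{2^it}\le12At^{-1/2}.
\]
Together with the bound on $\PP(\CB)$, this proves \eqref{eq:finvol}.

Let $Q(m,n)$ denote the supremum in \eqref{eq:DL}. It is the total variation of a spectral measure, so it can be computed using continuous $f$ only. For such $f$ we have $f(H_\Lambda)\delta_m\to f(H)\delta_m$ as $\Lambda\uparrow\LL$. Thus $Q(m,n)\le\liminf Q_\Lambda(m,n)$, and \eqref{eq:DL} follows from Fatou's lemma.

By \eqref{eq:hyp} and \eqref{eq:DL}, almost surely $\sum_ne^{\gamma S(m,n)}Q(m,n)<\infty$ for every $m$. In that case each orbit $\{e^{-isH}\delta_m:s\in\R\}$ is precompact, and $H$ has pure point spectrum by the RAGE theorem. The eigenvalues are simple by constancy of the Wronskian. Hence a normalized eigenfunction obeys $|\psi(m)\psi(n)|\le Q(m,n)$. Choosing $m$ with $\psi(m)\ne0$ and using $|S(m,n)-S(0,n)|\le|m|+1$, we obtain the stated decay.
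\end{proof}

\section{Exact Rates and the Spectral Transition for Decaying Potentials}\label{s:decay}

In this section we assume \eqref{eq:decay} and prove Theorems~\ref{t:lyap} and \ref{t:critical}. For $\LL=\Z$ the assumption is invariant under $n\mapsto1-n$, so it is enough to establish asymptotics as $n\to+\infty$. Note that $S(0,n)=(2\lambda^2+o(1))h_n$.

\subsection{Estimates at a Fixed Energy}

The first lemma allows us to disregard any finite set of energies.

\begin{lemma}\label{l:noatom}
For each $E\in\R$, almost surely $\mu(\{E\})=0$.
\end{lemma}

\begin{proof}
Given the values $V(n)$, $n\le0$, at most one line of initial data $\vec u(0)$ yields a solution that decays at $-\infty$ (or satisfies the boundary condition). So it suffices to show that, for a fixed $\vec u(0)\ne0$, the event $D=\{u(n)\to0\text{ as }n\to+\infty\}$ has probability zero.

For a line $x\subset\R^2$, let $p_n(x)$ be the probability that the solutions with data in $x$ at time $n$ tend to zero. Two independent solutions cannot both tend to zero, so at most one line $x_n$ has $p_n(x_n)>1/2$. By L\'evy's zero-one law, $p_n(\R\vec u(n))=\PP(D\mid V(1),\ldots,V(n))\to1$ almost surely on $D$. Thus, if $\PP(D)>0$, there is an $N$ such that with positive probability $\vec u(n)\in x_n$ for all $n\ge N$.

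The nonrandom lines $x_{n-1}$ and $x_n$ determine whether $u(n)=0$, and if $u(n)\ne0$ they determine $V(n)$. So with positive probability $V$ takes prescribed values on a nonrandom set that contains at least one of any two consecutive large integers. This is impossible, because $\PP(V(n)=c)^2\le1-s_n$ for every $c$, and $S(0,n)\to\infty$.
\end{proof}

It is therefore enough to prove Theorem~\ref{t:lyap} for $E$ in the interior of a fixed compact interval $I\subset(-2,2)\setminus\{0\}$. From now on, constants may depend on $I$ and on the law of $V$. The next lemma is a multiplicative form of the Pr\"ufer variable computation in \cite{KLS}.

\begin{lemma}\label{l:mart}
Let $t\in\R$, $E\in I$, $m\ge0$, and $\|\vec v\|=1$. There is a positive martingale $(Z_n)_{n\ge m}$ with $Z_m=1$, for the filtration generated by $V(1),V(2),\ldots$, such that
\[
\|T^E(n,m)\vec v\|^t=Z_n\exp\Big[\big(t+\tfrac{t^2}2\big)\beta(E)(h_n-h_m)+O\Big(1+\sum_{j=1}^nj^{-3\alpha}\Big)\Big].
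\]
The implied constant is nonrandom and does not depend on $E$, $\vec v$, $m$, or $n$.
\end{lemma}

\begin{proof}
Write $E=2\cos\kappa$ with $0<\kappa<\pi$. Let $\vec u(m)=\vec v$ and $\zeta_j=u(j+1)-e^{-i\kappa}u(j)$, so that $|\zeta_j|$ is comparable to $R_u(j)$. Define $\theta_j$ by $e^{i\kappa}\zeta_{j-1}=|\zeta_{j-1}|e^{i\theta_j}$; it depends only on the values $V(l)$ with $l<j$. With $y_j=V(j)/\sin\kappa$, equation \eqref{eq:eve} becomes $\zeta_j=|\zeta_{j-1}|(e^{i\theta_j}-y_j\sin\theta_j)$. Thus $\chi_j=|\zeta_j/\zeta_{j-1}|$ and $\theta_j$ obey
\[
\chi_j^2=1-y_j\sin2\theta_j+y_j^2\sin^2\theta_j,\qquad\theta_{j+1}=\theta_j+\kappa+O(j^{-\alpha})\pmod{2\pi}.
\]
Expanding the logarithm gives
\[
\log\chi_j=-\tfrac12y_j\sin2\theta_j+\tfrac18y_j^2(1-2\cos2\theta_j+\cos4\theta_j)+O(j^{-3\alpha}).
\]
Let $\E_j$ denote the average over $V(j)$. Since $\E y_j=0$ for large $j$ and $\E y_j^2=8\beta(E)j^{-2\alpha}+O(j^{-3\alpha})$, we find
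\[
\log\E_j\chi_j^t=\beta(E)j^{-2\alpha}\Big[t+\tfrac{t^2}2-2t\cos2\theta_j+\big(t-\tfrac{t^2}2\big)\cos4\theta_j\Big]+O(j^{-3\alpha}).
\]
For $l\in\{2,4\}$, the number $e^{il\kappa}-1$ is bounded away from zero on $I$, and
\[
(e^{il\kappa}-1)\sum_{m<j\le n}j^{-2\alpha}e^{il\theta_j}=\sum_{m<j\le n}j^{-2\alpha}\big(e^{il\theta_{j+1}}-e^{il\theta_j}\big)+O\Big(\sum_{j=1}^nj^{-3\alpha}\Big).
\]
The first sum on the right is bounded, by summation by parts. The lemma follows with $Z_n=\prod_{m<j\le n}\chi_j^t/\E_j\chi_j^t$.
\end{proof}

\subsection{Lyapunov Behavior in the Subcritical Case}

Here we argue as in \cite{B+}, applying a large deviation estimate at the eigenvalues of an independent block.

\begin{proof}[Proof of Theorem~\ref{t:lyap} for $\alpha<1/2$]
In this case $h_n$ is comparable to $n^{1-2\alpha}$, and the error in Lemma~\ref{l:mart} is $o(h_n)$. Apply Markov's inequality with small $t$ of either sign and $\vec v=\vec e_1,\vec e_2$. This shows that for every $\e>0$ there are $C,c>0$ with
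\[
\PP\Big(\big|\log\|T^E(j,i)\|-\beta(E)(h_j-h_i)\big|>\e h_n\Big)\le Ce^{-ch_n}
\]
for all $0\le i\le j\le n$ and $E\in I$. Let $\Lambda_m=[-m,m]\cap\LL$. The eigenvalues of $H_{\Lambda_m}$ are independent of the potential on $(m,\infty)$. By the Borel--Cantelli lemma, the following therefore holds almost surely. For all $\e>0$, all integers $q\ge2$, and all large $m$, every eigenvalue $E'\in I$ of $H_{\Lambda_m}$ satisfies
\begin{equation}\label{eq:atE'}
\big|\log\|T^{E'}(j,i)\|-\beta(E')(h_j-h_i)\big|\le\e h_m\quad\text{for }m\le i\le j\le qm.
\end{equation}

By Theorem~\ref{t:main}, $\mu$ is almost surely pure point. Let $E$ be an eigenvalue in the interior of $I$, with eigenfunction $\psi$. Restricting $\psi$ to $\Lambda_m$ and using its decay, we see that for large $m$ the operator $H_{\Lambda_m}$ has an eigenvalue $E'\in I$ with $|E-E'|\le e^{-bh_m}$, where $b=\gamma\lambda^2$. Take $\e<b/3$, and put
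\[
w_j=e^{-\beta(E')(h_j-h_m)},\qquad F=\max_{m\le j\le qm}w_j\|T^E(j,m)\|.
\]
The identity
\[
T^E(j,m)-T^{E'}(j,m)=(E-E')\sum_{m<i\le j}T^{E'}(j,i)\,\vec e_1\vec e_1^\top\,T^E(i-1,m)
\]
and \eqref{eq:atE'} give $w_j\|T^E(j,m)-T^{E'}(j,m)\|\le qm\,e^{(\e-b)h_m}F$. For large $m$, this implies first that $F\le2e^{\e h_m}$, and then that the left side is at most $\frac12e^{-\e h_m}$. Since $\e$ is arbitrarily small, we conclude that for each $q$,
\[
\log\|T^E(j,m)\|=\beta(E)(h_j-h_m)+o(h_m)\quad\text{uniformly for }m\le j\le qm.
\]
Taking $q=2$ and halving $n$ repeatedly gives $\log\|T^E(n,0)\|\le(\beta(E)+o(1))h_n$. With $m=\lceil n/q\rceil$, we then get
\[
\log\|T^E(n,0)\|\ge\log\|T^E(n,m)\|-\log\|T^E(m,0)\|\ge\beta(E)(h_n-2h_m)-o(h_n).
\]
As $q$ is arbitrary, $\log\|T^E(n,0)\|/h_n\to\beta(E)$.

The rate of $\psi$ now follows by a standard argument; compare \cite[Section~8]{LS}. Apply Lemma~\ref{l:tri} to a solution independent of $\psi$, normalized by $R_0=1$ and $x_0=0$. Since $\psi$ is bounded, this solution has $R_n=e^{(\beta(E)+o(1))h_n}$. Thus $x_n$ has a limit $x_\infty$, and $|x_n-x_\infty|\le e^{-(2\beta(E)+o(1))h_n}$. By \eqref{eq:tri}, the solution with initial data $O_0(-x_\infty,1)^\top$ has norm at most
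\[
R_n|x_n-x_\infty|+R_n^{-1}\le e^{-(\beta(E)+o(1))h_n}
\]
at time $n$. It tends to zero, so it is a multiple of $\psi$. The matching lower bound is $R_\psi(n)\ge R_\psi(0)/\|T^E(n,0)\|$.
\end{proof}

\subsection{Lyapunov Behavior in the Critical Case}

When $\alpha=1/2$, the large deviation probabilities are only small negative powers of $n$, and they do not survive a union bound over energies. Instead we study the joint law of the potential and an energy drawn from $\mu$. This is a change of measure by a positive martingale, as in the work of Kahane and Peyri\`ere \cite{KP}. For a related description of eigenvectors, see \cite{RV}.

If $\LL=\Z$, let $\Phi=\R/\pi\Z$ with the uniform probability measure $\varsigma$. If $\LL=\Z_+$, let $\Phi=\{0\}$ with the unit mass $\varsigma$. For $(E,\phi)\in\R\times\Phi$, let $u$ be the solution with $\vec u(0)=\pm(\cos\phi,\sin\phi)^\top$, and put
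\[
f_N(V,E,\phi)=\pi^{-1}R_u(N)^{-2}R_u(-N)^{-2}.
\]
The last factor is omitted if $\LL=\Z_+$. We need the following formula of Carmona \cite{C}, and we recall its proof.

\begin{lemma}\label{l:carmona}
For every bounded $V$, the measures $\big(\int f_N\,\dd\varsigma\big)\dd E$ have mass at most $2$ and converge weakly to $\mu$.
\end{lemma}

\begin{proof}
Let $\LL=\Z$, and let $\vartheta_\pm\in\R/\pi\Z$ be the argument of $\vec u(\pm N)$. By \eqref{eq:wronsk},
\[
\partial_\phi\vartheta_\pm=R_u(\pm N)^{-2},\qquad
\partial_E\vartheta_+=-\frac{\sum_{0<j\le N}u(j)^2}{R_u(N)^{2}},\qquad
\partial_E\vartheta_-=\frac{\sum_{-N<j\le0}u(j)^2}{R_u(-N)^{2}}.
\]
So the Jacobian of $(E,\phi)\mapsto(\vartheta_+,\vartheta_-)$ has modulus $\pi f_N\sum_{-N<j\le N}u(j)^2$. The preimages of almost every $(\vartheta_+,\vartheta_-)$ correspond to the eigenfunctions $\psi$ of the operator on $(-N,N]$ with these boundary conditions, and $R_\psi(0)^2=1/\sum_{-N<j\le N} u(j)^2$. By the area formula, our measure is the average over boundary conditions of the finite-volume analogs of $\mu$.

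These analogs have mass $2$, and their moments of order less than $N$ agree with those of $\mu$. Since $\mu$ has compact support, they converge weakly to $\mu$, uniformly in the boundary conditions. For $\LL=\Z_+$, use the map $E\mapsto\vartheta_+$ in the same way.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lyap} for $\alpha=1/2$]
On the compact space $[-K,K]^{\LL}\times I\times\Phi$, consider the measures
\[
\dd\Q_N=f_N\,\dd\PP\,\dd E\,\dd\varsigma,
\]
and let $\Q$ be a weak limit of a subsequence. By Lemma~\ref{l:carmona} and bounded convergence, the $(V,E)$-marginal of $\Q$ over the interior of $I$ is $\dd\PP(V)\,\dd\mu(E)$. So it suffices to prove the two asymptotic formulas $\Q$-almost everywhere.

Write $R_n=R_u(n)$ and $\beta=\beta(E)$. The error in Lemma~\ref{l:mart} is now bounded, and $h_n=\log n+O(1)$. Thus, for fixed $(E,\phi)$ and $t$,
\begin{equation}\label{eq:compar}
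C_t^{-1}Z_n\le R_n^t\,n^{-\beta(t+t^2/2)}\le C_tZ_n,\qquad n\ge1,
\end{equation}
where $Z$ is a positive martingale of mean one that depends on $t$. For $t=-2$ the power of $n$ disappears. In particular $\E R_{-N}^{-2}\le C$ if $\LL=\Z$, and this factor is independent of the right half-line. By optional stopping,
\begin{equation}\label{eq:tilt}
\E(Ff_N)\le C\,\E(FR_\tau^{-2})
\end{equation}
for every stopping time $1\le\tau\le N$ and every $F\ge0$ determined by $V(1),\ldots,V(\tau)$.

Fix $\delta\ne0$ and $L>0$. Let $\tau$ be the first $j\ge1$ with $R_j^\delta j^{\beta(\delta-\delta^2/2)}>L$. For $n\le N$, apply \eqref{eq:tilt}, and then \eqref{eq:compar} with $t=\delta-2$, for which $t+t^2/2=\delta^2/2-\delta$. This gives
\[
\E(\chi_{\{\tau\le n\}}f_N)\le\frac CL\,\E\Big(\chi_{\{\tau\le n\}}R_\tau^{\delta-2}\tau^{\beta(\delta-\delta^2/2)}\Big)\le\frac{C_\delta}L,
\]
uniformly in $(E,\phi)$. The set $\{\tau\le n\}$ is open, so $\Q(\tau\le n)\le C_\delta/L$ for all $n$. Hence $\sup_jR_j^\delta j^{\beta(\delta-\delta^2/2)}<\infty$ holds $\Q$-almost everywhere. Letting $\delta\to0$ through sequences of both signs, we obtain
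\begin{equation}\label{eq:Rn}
R_n=n^{-\beta+o(1)}\qquad\Q\text{-almost everywhere}.
\end{equation}

It remains to estimate the norm. Let $D_i=\max\{\|T^E(j,2^i)\|:2^i\le j\le2^{i+1}\}$. Lemma~\ref{l:mart} with $t=4$ and Doob's inequality give $\PP(D_i>L)\le CL^{-4}$, so $\E D_i^3\le C$. Using \eqref{eq:tilt}, the bound $R_{2^{i+1}}\ge R_{2^i}/D_i$, and independence, we find for $N\ge2^{i+1}$ that
\[
\E(D_if_N)\le C\,\E\big(R_{2^i}^{-2}\big)\,\E D_i^3\le C.
\]
Thus $\int D_i\,\dd\Q\le C$, and $\Q$-almost everywhere $D_i\le i^2$ for all large $i$. By \eqref{eq:tri}, we have $|x_j-x_{2^i}|\le D_i/(R_jR_{2^i})$ for $2^i\le j\le2^{i+1}$. With \eqref{eq:Rn}, this yields $|x_n-x_0|\le n^{2\beta+o(1)}$. A second use of \eqref{eq:tri} now gives $\|T^E(n,0)\|=n^{\beta+o(1)}$.
\end{proof}

\subsection{Proof of the Spectral Transition}

The last step is deterministic. It is a variant of the power-law subordinacy argument of Jitomirskaya and Last \cite{JL}.

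\begin{proof}[Proof of Theorem~\ref{t:critical}]
The spectrum outside $[-2,2]$ is discrete. By Lemma~\ref{l:noatom}, we may disregard the energies with $E^2\in\{4,4-\lambda^2\}$. Let $E$ and $u$ be as in Theorem~\ref{t:lyap}, with $R_u(0)=1$. If $E^2>4-\lambda^2$, then $\beta=\beta(E)>1/2$, so $u\in\ell^2(\LL)$ and $E$ is an eigenvalue. This proves the first assertion.

Now let $E^2<4-\lambda^2$, so that $d:=1-2\beta\in(0,1)$. We show that $\mu$ has local dimension $d$ at $E$. This also excludes atoms and an absolutely continuous part.

For the upper bound on the mass, let $j\in\{0,1\}\cap\LL$, $\eta=1/L$ with $L\in\Z_+$, and $g=(H-E-i\eta)^{-1}\delta_j$. Then $\|g\|^2=\eta^{-1}\operatorname{Im}g(j)$, and for $n>j$,
\[
T^E(n,j)\vec g(j)=\vec g(n)-i\eta\sum_{j<k\le n}g(k)\,T^E(n,k)\vec e_1.
\]
Let $w$ be a solution whose Wronskian with $u$ is one. Then $R_w(n)\le n^{\beta+o(1)}$ and $\|T^E(n,k)\|\le R_u(n)R_w(k)+R_w(n)R_u(k)$, so
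\[
\sum_{1\le k,n\le L}\|T^E(n,k)\|^2\le L^{2+o(1)}.
\]
Since $\|T^E(n,j)\vec g(j)\|\ge|g(j)|/\|T^E(n,j)\|$, the Cauchy--Schwarz inequality gives
\[
|g(j)|^2L^{d+o(1)}\le\sum_{j<n\le L}\|T^E(n,j)\vec g(j)\|^2\le L^{o(1)}\|g\|^2\le L^{o(1)}\eta^{-1}|g(j)|.
\]
The spectral measure of $\delta_j$ gives $[E-\eta,E+\eta]$ mass at most $2\eta\operatorname{Im}g(j)$. Hence
\[
\mu([E-\eta,E+\eta])\le\eta^{d+o(1)}.
\]

For the lower bound, fix $\e\in(0,1)$ and an integer $q>1/\e$. Let $P_\ell(x)=\cos\big(\ell\arccos\frac{x}{K+3}\big)$. On $[-K-2,K+2]$ we have $|P_\ell|\le1$ and $|P_\ell'|\le C\ell$. Moreover, $|P_\ell'(E)|\ge c\ell$ for at least one $\ell\in\{L,L+1\}$. For this $\ell$, the polynomial
\[
p(x)=\Big(\frac{P_\ell(x)-P_\ell(E)}{(x-E)P_\ell'(E)}\Big)^q
\]
has degree at most $qL$, satisfies $p(E)=1$, and obeys $|p(x)|\le C\min\{1,(L|x-E|)^{-q}\}$ on the spectrum. Since $u(j)=\sum_k[p(H)\delta_j](k)\,u(k)$, the Cauchy--Schwarz inequality gives
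\[
1=R_u(0)^2\le\int p^2\,\dd\mu\sum_{k\in\LL,\ |k|\le qL+1}u(k)^2\le L^{d+o(1)}\Big(\mu\big([E-L^{\e-1},E+L^{\e-1}]\big)+L^{-2}\Big).
\]
Thus $\mu([E-L^{\e-1},E+L^{\e-1}])\ge L^{-d+o(1)}$. Letting $\e\to0$ completes the proof.
\end{proof}

\end{document}
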